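\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\bbC{\mathbb{C}}\def\bbN{\mathbb{N}}\def\bbZ{\mathbb{Z}}
\def\bfk{\mathbf{k}}
\def\frakL{\mathfrak{L}}\def\frakM{\mathfrak{M}}\def\frakS{\mathfrak{S}}
\def\calA{\mathcal{A}}\def\calE{\mathcal{E}}\def\calK{\mathcal{K}}
\def\calN{\mathcal{N}}\def\calS{\mathcal{S}}\def\calV{\mathcal{V}}
\def\calW{\mathcal{W}}
\def\sfa{\mathsf{a}}\def\sfb{\mathsf{b}}
\def\vep{\varepsilon}\def\RL{R^\Lambda}\def\tT{\widetilde T}
\def\JM{{\mathrm{JM}}}
\DeclareMathOperator{\Z}{Z}\DeclareMathOperator{\Tr}{tr}
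\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\Rees}{Rees}\DeclareMathOperator{\cro}{cr}

\title[Quiver-Hecke algebras with loops]
{Quiver-Hecke algebras with loops and the integral cohomology of quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any finite quiver, loops allowed, we identify the integral equivariant
cohomology ring of the Nakajima quiver variety with the Jucys-Murphy center of the
cyclotomic quiver-Hecke algebra. We prove that the center and the cocenter are free,
compute both for all values of the parameters, and deduce that the cohomology ring is
a Rees algebra of the center over any commutative ring. If each vertex carries a loop,
we also give explicit integral bases of the cocenter and of the homology.
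\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

By the work of Lehn-Sorger \cite{LS} and Vasserot \cite{V}, the cup product on the
Hilbert scheme of $n$ points in the plane is governed by the center of the group algebra
of $\frakS_n$. Shan, Varagnolo and Vasserot \cite[thm.~3]{SVV} extended this to all quiver
varieties of the Jordan quiver. Over a field of characteristic zero, their equivariant
cohomology rings are Rees algebras of the centers of degenerate cyclotomic Hecke algebras.
The same paper has parallel results for Dynkin quivers, see also \cite{BHLW}, \cite{We}.
Its authors suggest that both cases should extend to quivers with loops, by means of the
algebras of Kang, Kashiwara and Park \cite{KKP}. We prove such an extension for every
finite quiver, with integer coefficients.

Several advances have been made since \cite{SVV}. McGerty and Nevins \cite{MN} proved that
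the Kirwan map is onto. The work closest to ours is that of Hu, Mathas, Shi and Webster
\cite{HMSW}. For a quiver without loops and any field, they identify the cohomology ring
with the \emph{Jucys-Murphy center}, i.e., with the image of the symmetric polynomials in the
cyclotomic quiver-Hecke algebra. They show that this is the whole center for cyclic quivers,
under a condition on the characteristic. The K-theoretic version of the Jordan case is
treated in \cite{KPS} and \cite{HMSW}. A description of the cohomology of a different kind,
through Coulomb branches, is given in \cite{OA}.

Loops bring a new feature. The center may be larger than the Jucys-Murphy center when
the weight of a loop is not invertible, and we determine the difference.
Loops also provide the method. If every vertex has a loop, then setting all weights to zero
removes the correction terms from the defining relations. For the Jordan quiver this is the
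degeneration to a wreath product used by Brundan \cite{B}. We find a spanning set of the
degenerate cocenter and observe that it is counted by Hausel's formula for the Betti numbers
\cite{Ha}. This upper bound meets a lower bound coming from geometry. Finally, the algebra of
an arbitrary quiver becomes a direct factor once loops are added to the quiver.

We now state the results in the order of the paper. Fix a finite quiver
$\Gamma=(I,\Omega)$, a framing $\Lambda\in\bbN^I$ and a dimension vector
$\alpha=\sum_in_i\alpha_i$. Let $\frakM$ be the quiver variety and $\frakL$ its central
fiber. The torus $T$ which rescales the arrows and the framing preserves the symplectic form,
and
$$\bfk=H^*_T(\mathrm{pt},\bbZ)=\bbZ[\hbar_h,\,y_{i,r}\,;\,h\in\Omega,\ i\in I,\
1\leqslant r\leqslant\Lambda_i].$$
Let $p_i$ be the product of the weights $\hbar_h$ of the loops at $i$, and set $p=\prod_ip_i$.
We say that $\Gamma$ has \emph{enough loops} if there is a loop at each vertex.

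Section 2 contains preliminaries. In Section 3 we define the cyclotomic quiver-Hecke algebra
$\RL(\alpha)$ over $\bfk$. We introduce elements $\gamma_c$, labelled by \emph{words} $c$,
which span its cocenter.

\medskip

{\bf Theorem 1.} {\sl For all $\Gamma,\Lambda,\alpha$ the following hold.

$(a)$ The $\bfk$-algebra $\RL(\alpha)$ is symmetric. Its center and its cocenter are free of
rank $\chi(\frakM)$, and both commute with arbitrary base change.

$(b)$ If $\Gamma$ has enough loops, the classes of the elements $\gamma_c$ such that $c$ is
standard (Definition \ref{def:standard}) form a basis of the cocenter.}

\medskip

In Section 4 we compare with quiver varieties and complete the proofs.
Let $G\subset T$ be the subtorus on which all $\hbar_h$ are equal to a single weight $\hbar$.
Given a commutative ring $\Bbbk$, let $\RL(\alpha)_1$ be the algebra over $\Bbbk[y_{i,r}]$
obtained by setting all $\hbar_h$ equal to $1$.

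\medskip

{\bf Theorem 2.} {\sl For all $\Gamma,\Lambda,\alpha$ the following hold.

$(a)$ The Kirwan map induces a graded $\bfk$-algebra isomorphism
$\Z(\RL(\alpha))^\JM\simeq H^*_T(\frakM,\bbZ)$.

$(b)$ If $K$ is a commutative $\bfk$-algebra in which $p$ is invertible, then
$$\Z(K\otimes_\bfk\RL(\alpha))=\Z(K\otimes_\bfk\RL(\alpha))^\JM\simeq
K\otimes_\bfk H^*_T(\frakM,\bbZ).$$

$(c)$ For any commutative ring $\Bbbk$ we have
$\Rees(\Z(\RL(\alpha)_1))\simeq H^*_G(\frakM,\Bbbk)$ as graded algebras, where the center is
filtered by the degree of symmetric polynomials.}

\medskip

For the Jordan quiver and a field of characteristic zero, part $(c)$ is
\cite[thm.~3(b)]{SVV}. If there are no loops then $p=1$, so part $(b)$ has no hypothesis and
removes the restrictions in \cite[thm.~A(3)]{HMSW}.

The last theorem describes the whole center without inverting $p$. It also covers the torus
$\tT=T\times\bbC^\times$ whose last factor rescales the symplectic form. For framed instantons
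of rank $r$ this is the full torus of dimension $r+2$. To each word $c$ we attach a monomial
$p^c$ in the $p_i$ and a homology class $[c]$ on $\frakL$. Integration over $[c]$ is the explicit
iterated residue \eqref{eq:pairing}.

\medskip

{\bf Theorem 3.} {\sl For all $\Gamma,\Lambda,\alpha$ the following hold.

$(a)$ The classes $[c]$ span $H^{\tT}_*(\frakL,\bbZ)$. The ring $H^*_{\tT}(\frakM,\bbZ)$ is the
quotient of the ring of symmetric polynomials by the common kernel of the residues
\eqref{eq:pairing}.

$(b)$ We have $\Tr(\RL(\alpha))\simeq\sum_c\bfk\,p^c\,[c]\subset H_*^T(\frakL,\bbZ)$, and
$$\Z(\RL(\alpha))\simeq\Big\{z\in H^*_T(\frakM,\bbZ)[p^{-1}]\ ;\
p^c\int_{[c]}z\in\bfk\ \text{ for all }c\Big\}.$$

$(c)$ Assume that $\Gamma$ has enough loops. Then the classes of the standard words form a
basis of $H^{\tT}_*(\frakL,\bbZ)$, and
$$\Z(\RL(\alpha))\,/\,\Z(\RL(\alpha))^\JM\simeq\bigoplus_{c\ \mathrm{standard}}\bfk/(p^c).$$
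If $\frakM\neq\emptyset$, the center of $K\otimes_\bfk\RL(\alpha)$ equals its Jucys-Murphy
center if and only if $p_i$ is invertible in $K$ for each $i$ with $n_i\geqslant 2$.}

\medskip

We do not realize the $\tT$-equivariant ring as a center. If some vertex has no loop, we obtain
freeness and an explicit spanning set, but no explicit basis. Two computations are deferred to
the appendices.

\section{Generalities}

For a commutative $\bfk$-algebra $K$ and a $\bfk$-module $M$ we write $KM=K\otimes_\bfk M$.

\subsection{Symmetric algebras}\label{ss:sym}
Let $A$ be an algebra over a commutative ring $K$. Its center is $\Z(A)$, its cocenter is
$\Tr(A)=A/[A,A]$, and $\Tr(a)$ is the class of $a$. The cocenter commutes with base change.
Suppose that $A$ is finite projective over $K$. A linear form $t$ on $\Tr(A)$ is
\emph{symmetrizing} if the pairing $t(ab)$ on $A$ is perfect. In this case
$z\mapsto t(z\,\cdot\,)$ is an isomorphism
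$$\Z(A)\simeq\Hom_K(\Tr(A),K).$$
So the center commutes with base change if $\Tr(A)$ is projective.

\subsection{Graded modules}
All polynomial variables have degree $1$, and $H^{2j}$ is placed in degree $j$. Let $M$ be a
graded module over a polynomial ring over $\bbZ$, such as $\bfk$. Its \emph{zero fiber} $M_0$ is
obtained by setting the variables of that ring to zero. We use the graded Nakayama lemma in
the following forms. If $M$ is bounded below, homogeneous elements which span $M_0$ also span
$M$. If $M$ is finitely generated and flat, it is free. A homogeneous map between free modules
of finite rank is invertible if its zero fiber is.

\subsection{Iterated residues}\label{ss:res}
Let $f$ be a fraction in $x_1,\dots,x_n$ over $K$ whose denominator is a product of factors
$x_l-a$ and $x_l-x_k-a$, with $a\in K$ and $k\neq l$. Expand $f$ at $x_n=\infty$ and take the
coefficient of $x_n^{-1}$. This is a fraction of the same kind in $x_1,\dots,x_{n-1}$, whose
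denominator consists of the factors not involving $x_n$. Repeating with $x_{n-1},\dots,x_1$
gives an element $\Res f\in K$. This operation commutes with base change and has the following
properties.

\begin{itemize}
\item[(R1)] If no factor of the denominator involves both $x_k$ and $x_{k+1}$, then
$\Res f=\Res s_k(f)$, where $s_k=(k,k+1)$.
\item[(R2)] If the denominator has no factor $x_1-a$, then $\Res f=0$.
\item[(R3)] Let $F_k\in K[x_1,\dots,x_k]$ be a product of factors as above, monic up to sign in
$x_k$, of degree $N_k$. Then $K[x]/(F_1,\dots,F_n)$ has the basis $\{x^a\,;\,0\leqslant a_k<N_k\}$,
and $\Res(fg/F_1\cdots F_n)$ is a perfect pairing on it.
\end{itemize}

Indeed, in (R1) the expansions in $x_k$ and $x_{k+1}$ commute, in (R2) the last function to be
expanded is a polynomial, and (R3) follows by induction from the case of one variable.

\section{The cocenter of quiver-Hecke algebras}

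\subsection{Quiver-Hecke algebras}

\subsubsection{Definition}
For $i,j\in I$ set $d_{ij}=\#\{h:i\to j\}+\#\{h:j\to i\}-2\delta_{ij}$ and
$$P_{ij}(u,v)=\prod_{h:i\to j}(v-u+\hbar_h),\qquad
a_i^\Lambda(u)=\prod_{r=1}^{\Lambda_i}(u-y_{i,r}).$$
Thus $p_i=P_{ii}(u,u)$. Define polynomials
$$Q_{ij}(u,v)=P_{ij}(u,v)P_{ji}(v,u)\quad(i\neq j),\qquad
Q_{ii}(u,v)=\frac{p_i^2-P_{ii}(u,v)P_{ii}(v,u)}{(u-v)^2}.$$
Let $n=\sum_in_i$, and let $I^\alpha$ be the set of sequences $\nu\in I^n$ in which each $i$
occurs $n_i$ times. The group $\frakS_n$ acts on the commutative ring
$\Pol=\bigoplus_{\nu\in I^\alpha}\bfk[x_1,\dots,x_n]\,e(\nu)$, where the $e(\nu)$ are orthogonal
idempotents. We write $f_\nu$ for the components of $f$. The ring $\Sym=\Pol^{\frakS_n}$ is the
tensor product over $i$ of the rings of symmetric polynomials in $n_i$ variables.

\begin{definition}
The \emph{quiver-Hecke algebra} $R(\alpha)$ is the $\bfk$-algebra generated by $\Pol$ and
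$\tau_1,\dots,\tau_{n-1}$ with the following relations, where $i=\nu_k$ and $j=\nu_{k+1}$:
\begin{itemize}
\item[$(a)$] $\tau_ke(\nu)=e(s_k\nu)\tau_k$, and $\tau_k\tau_l=\tau_l\tau_k$ if $|k-l|>1$,
\item[$(b)$] $\tau_k^2e(\nu)=Q_{ij}(x_k,x_{k+1})\,e(\nu)$,
\item[$(c)$] $(\tau_kx_l-x_{s_k(l)}\tau_k)e(\nu)=
\delta_{ij}\,p_i\,(\delta_{l,k+1}-\delta_{l,k})\,e(\nu)$,
\item[$(d)$] $(\tau_{k+1}\tau_k\tau_{k+1}-\tau_k\tau_{k+1}\tau_k)e(\nu)=
\delta_{i,\nu_{k+2}}\,p_i\,
\dfrac{Q_{ij}(x_{k+2},x_{k+1})-Q_{ij}(x_k,x_{k+1})}{x_{k+2}-x_k}\,e(\nu)$.
\end{itemize}
The \emph{cyclotomic quotient} $\RL(\alpha)$ is the quotient by the two-sided ideal generated by
$a^\Lambda(x_1)=\sum_\nu a^\Lambda_{\nu_1}(x_1)e(\nu)$.
\end{definition}

These are algebras of the kind studied in \cite{KKP}, with each $\tau_k$ modified by a
polynomial. Without loops they are the usual quiver-Hecke algebras. For the Jordan quiver we
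have $Q_{ii}=1$ and $p_i=\hbar$, and we get the degenerate affine Hecke algebra of
\cite[sec.~4.1]{SVV}.

\subsubsection{The faithful representation}\label{ss:faithful}
Set $\Delta=\sum_\nu\prod_{k<l,\,\nu_k=\nu_l}(x_l-x_k)\,e(\nu)$ and
$\calA=\Pol[\Delta^{-1}]\rtimes\frakS_n$. For $k\neq l$ put
$$A_{kl}=\sum_\nu\frac{P_{\nu_k\nu_l}(x_k,x_l)}{(x_l-x_k)^{\delta_{\nu_k\nu_l}}}\,e(\nu),\qquad
B_{kl}=\sum_{\nu_k=\nu_l}\frac{p_{\nu_k}}{x_l-x_k}\,e(\nu),\qquad C_{kl}=A_{kl}A_{lk}.$$
The elements $\varphi_k=s_kA_{k,k+1}$ satisfy the braid relations, so they define elements
$\varphi_w$ for $w\in\frakS_n$. We have $\varphi_k^2=C_{k,k+1}$. Define $\tau_w$ by choosing a
reduced word for $w$.

\begin{lemma}\label{lem:PBW}
(a) The assignment $\tau_k\mapsto\varphi_k+B_{k,k+1}$ embeds $R(\alpha)$ in $\calA$, and the
$\tau_w$ form a basis of $R(\alpha)$ as a right $\Pol$-module. This remains true after any base
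change.

(b) The $\bfk$-module $\RL(\alpha)$ is finitely generated.
\end{lemma}

\begin{proof}
Put $q_{kl}=C_{kl}+B_{kl}^2=\sum_\nu Q_{\nu_k\nu_l}(x_k,x_l)e(\nu)$. Relations $(a)$, $(b)$, $(c)$
in $\calA$ are immediate, since $B_{lk}=-B_{kl}$. For $(d)$ take $k=1$ and expand, using
$B_{12}B_{23}=B_{13}(B_{12}+B_{23})$. The coefficients of $\varphi_w$ in $\tau_1\tau_2\tau_1$ and
$\tau_2\tau_1\tau_2$ agree for $w\neq 1$. For $w=1$ they are $B_{13}q_{12}+B_{12}B_{13}B_{23}$ and
$B_{13}q_{23}+B_{12}B_{13}B_{23}$. This gives $(d)$. The relations show that the $\tau_w$ span.
Their images are triangular with respect to the basis $\frakS_n$, and the diagonal coefficients
are not zero divisors. This proves $(a)$.

For $(b)$ we argue as in \cite{KK}. The element
$\psi_k=s_k\sum_\nu P_{\nu_k\nu_{k+1}}(x_k,x_{k+1})e(\nu)$ lies in $R(\alpha)$. So the cyclotomic
ideal contains
$$\psi_{k-1}\cdots\psi_1\,a^\Lambda(x_1)\,\psi_1\cdots\psi_{k-1}\,e(\nu)=
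a^\Lambda_{\nu_k}(x_k)\prod_{l<k}P_{\nu_l\nu_k}(x_l,x_k)P_{\nu_k\nu_l}(x_k,x_l)\,e(\nu).$$
Up to sign, this polynomial is monic in $x_k$ over $\bfk[x_1,\dots,x_{k-1}]$.
\end{proof}

We grade $R(\alpha)$ as a subalgebra of $\calA$. The ring $\Sym$ is central. The
\emph{Jucys-Murphy center} $\Z(K\RL(\alpha))^\JM$ is the image of $K\Sym$ in $K\RL(\alpha)$.

\subsubsection{The symmetrizing form}
Consider the $\frakS_n$-invariant fraction
$$\mu=\sum_\nu\prod_ka^\Lambda_{\nu_k}(x_k)^{-1}\prod_{k<l}C_{kl}^{-1}\,e(\nu).$$
Write $b\in R(\alpha)$ as $b=\sum_ww\,b_w$ with $b_w\in\Pol[\Delta^{-1}]$, and set
\begin{equation}\label{eq:t}
t(b)=\sum_\nu\Res\,(b_1\mu)_\nu.
\end{equation}
This definition imitates Opdam's formula for the trace of an affine Hecke algebra \cite{Op}.
The following is proved in Appendix \ref{app:form}.

\begin{proposition}\label{prop:form}
The map $t$ factors to a homogeneous linear form on $\Tr(\RL(\alpha))$. If $\Gamma$ has enough
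loops, then $\RL(\alpha)$ is free over $\bfk$ and $t$ is symmetrizing.
\end{proposition}

\subsection{Words}
A \emph{word} of weight $\alpha$ is a sequence $c=((i_1,m_1,b_1),\dots,(i_\ell,m_\ell,b_\ell))$
with $i_k\in I$, $m_k\geqslant 1$, $b_k\geqslant 0$ and $\sum_km_k\alpha_{i_k}=\alpha$. It cuts
$[1,n]$ into consecutive \emph{blocks} of sizes $m_1,\dots,m_\ell$. Call $k$ a \emph{link} if $k$
and $k+1$ lie in the same block. Let $z_k$ be the first variable $x_l$ of the $k$-th block. Set
$\nu_c=(i_1^{m_1},\dots,i_\ell^{m_\ell})$, $z^b=\prod_kz_k^{b_k}$ and
$$\gamma_c=\Big(\prod_{k\ \mathrm{link}}\tau_k\Big)\,z^b\,e(\nu_c),\qquad
p^c=\prod_{k=1}^\ell p_{i_k}^{m_k-1}.$$
The product over the links is taken in increasing order.

\begin{lemma}\label{lem:words}
The elements $\Tr(\gamma_c)$ span $\Tr(R(\alpha))$, hence also $\Tr(\RL(\alpha))$.
\end{lemma}

\begin{proof}
We use cyclic shifts, as in \cite{GP}. We treat $\Tr(\tau_wf)$, with $f\in\Pol$, by induction on
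the length of $w$, and compute modulo shorter terms. If $w=uu'$ and the lengths add, then
$\Tr(\tau_wf)\equiv\Tr(\tau_{u'}f\tau_u)$. This is either a sum of shorter terms, or congruent to
some $\Tr(\tau_{u'u}f')$ of the same length. So we may replace $w$ by $u'u$.

Suppose that $w=w's_ks_{k+1}\cdots s_{n-1}$ with $w'\in\frakS_k$, as holds for $k=n$. If
$w'\notin\frakS_{k-1}$, write $w'=us_{k-1}u'$ with $u,u'\in\frakS_{k-1}$ and additive lengths.
As $u'$ commutes with $s_k,\dots,s_{n-1}$, we can shift it to the front. This lowers $k$ by one.
Once $w'\in\frakS_{k-1}$, we repeat the procedure with $w'$. In the end $w$ is the product of the
$s_k$ over the links of a decomposition into blocks.

Finally, $\Tr(\tau_wfg)\equiv\Tr(\tau_wf\,w^{-1}(g))$ for $g\in\Pol$. So only the $e(\nu)$ with
$\nu$ constant on the blocks contribute, and each variable may be replaced by the first one of
its block.
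\end{proof}

\subsection{Standard words}\label{ss:standard}
A \emph{type} is a pair $\sfa=(i,m)$ with $i\in I$ and $m\geqslant 1$. For $\sfa=(i,m)$ and
$\sfb=(j,m')$ set
$$\Lambda_\sfa=\Lambda_i,\qquad D(\sfa,\sfb)=d_{ij}\min(m,m').$$
In Section \ref{ss:standard} we assume that $\Gamma$ has enough loops, so that
$D(\sfa,\sfb)\geqslant 0$.

\subsubsection{Straightening}
A \emph{letter} is a pair $(\sfa,r)$ formed by a type and an integer. Fix a total order on
letters such that $(\sfa,r)<(\sfa,r+1)$. The $k$-th letter $(\sfa_k,r_k)$ of a word $c$ is given
by
$$\sfa_k=(i_k,m_k),\qquad r_k=\Lambda_{\sfa_k}+\sum_{s<k}D(\sfa_s,\sfa_k)-1-b_k.$$
A word is determined by its letters. We order the words lexicographically by their letters.

\begin{definition}\label{def:standard}
A word is \emph{standard} if $r_k\geqslant 0$ for all $k$, and if for all $j<k$ we have
$$r_k<\Lambda_{\sfa_k}+\sum_{s<j}D(\sfa_s,\sfa_k)\ \Longrightarrow\
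(\sfa_j,r_j)\leqslant(\sfa_k,r_k).$$
Let $\Std(\alpha)$ be the finite set of standard words of weight $\alpha$.
\end{definition}

Fix a sequence of types $\underline\sfa$. For $F\in\bbZ[z_1,\dots,z_\ell]$ define
$[\underline\sfa,F]\in\Tr(\RL(\alpha)_0)$ by linearity from $[\underline\sfa,z^b]=\Tr(\gamma_c)$.
It vanishes if $z_1^{\Lambda_{\sfa_1}}$ divides $F$. The next relation is proved in Appendix
\ref{app:relations}.

\begin{proposition}\label{prop:swap}
If $(z_{k+1}-z_k)^{D(\sfa_k,\sfa_{k+1})}$ divides $F$, then $[\underline\sfa,F]$ is unchanged when
we exchange $\sfa_k$ with $\sfa_{k+1}$ and $z_k$ with $z_{k+1}$.
\end{proposition}

\begin{proposition}\label{prop:span}
The elements $\Tr(\gamma_c)$ with $c\in\Std(\alpha)$ span $\Tr(\RL(\alpha))$.
\end{proposition}

\begin{proof}
By the Nakayama lemma we may work in the zero fiber. We express the class of a non-standard
word $c$ through smaller words with the same multiset of types and the same sum $\sum_kb_k$.
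There are finitely many such words, so this suffices by Lemma \ref{lem:words}. For
$j\leqslant k$ set
$$F_{jk}=z^b\prod_{j\leqslant s<k}(1-z_s/z_k)^{D(\sfa_s,\sfa_k)}.$$
Suppose that $F_{jk}$ is a polynomial. Its monomials other than $z^b$ arise by moving powers of
$z_k$ to earlier variables, so they correspond to words smaller than $c$. By Proposition
\ref{prop:swap}, we may move the $k$-th block of $[\underline\sfa,F_{jk}]$, together with its
variable, to the $j$-th place.

If $r_k<0$, then $F_{1k}$ is a polynomial divisible by $z_k^{\Lambda_{\sfa_k}}$. Moving the $k$-th
block to the first place gives $[\underline\sfa,F_{1k}]=0$, and we are done.

Otherwise the implication in Definition \ref{def:standard} fails for some $j<k$. Its hypothesis
says exactly that $F_{jk}$ is a polynomial. After the move, each word which occurs has the same
first $j-1$ letters as $c$. Its $j$-th letter is $(\sfa_k,r)$ with $r\leqslant r_k$. Since
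$(\sfa_k,r_k)<(\sfa_j,r_j)$, these words are also smaller than $c$.
\end{proof}

\subsubsection{Counting}
Let $N=(N_\sfa)$ be a finitely supported family in $\bbN$. Set
$|N|=\sum_{i,m}mN_{(i,m)}\alpha_i$, $\Lambda\cdot N=\sum_\sfa\Lambda_\sfa N_\sfa$ and
$(q)_N=\prod_\sfa\prod_{j=1}^{N_\sfa}(1-q^j)$. Extend $D$ bilinearly, and define
\begin{equation}\label{eq:Phi}
\Phi_\Lambda=\sum_N\frac{q^{-\Lambda\cdot N-D(N,N)/2}}{(q)_N}\,X^{|N|},\qquad
d_\alpha=\sum_i\Lambda_in_i+\frac12\sum_{i,j}d_{ij}n_in_j.
\end{equation}
For a word $c$ with $\nu_c=\nu$ put
\begin{equation}\label{eq:dim}
\dim c=\sum_i\Lambda_in_i+\sum_{k<l}d_{\nu_k\nu_l}-\ell-\sum_kb_k.
\end{equation}

The proof below is a form of Dhar's burning algorithm for the parking functions of \cite{PS}.
Similar combinatorics appears for symmetric quivers and free vertex algebras in \cite{DM}. The
use of the matrix $D$ for quivers with enough loops goes back to \cite{Mo}.

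\begin{lemma}\label{lem:count}
We have $\sum_\alpha X^\alpha q^{-d_\alpha}\sum_{c\in\Std(\alpha)}q^{\dim c}=\Phi_\Lambda/\Phi_0$.
\end{lemma}

\begin{proof}
Take a finite multiset of letters $(\sfa,r)$ with $r\geqslant 0$. As long as possible, extract the
least remaining letter such that $r<\Lambda_\sfa+\sum_sD(\sfa_s,\sfa)$, where $\sfa_s$ runs over
the types of the letters already extracted. The extracted letters form a standard word. Let $N'$
count its types. The letters left over satisfy $r\geqslant\Lambda_\sfa+D(N',\sfa)$. As
$D\geqslant 0$, the thresholds never decrease during the process. So each pair formed by a
standard word and such a remainder arises exactly once.

Let $\beta_{N'}$ be the sum of $q^{\sum r_k}$ over the standard words whose types are counted by
$N'$. We have shown that
$$\frac1{(q)_N}=\sum_{N'+N''=N}\beta_{N'}\,\frac{q^{\Lambda\cdot N''+D(N',N'')}}{(q)_{N''}}.$$
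Multiplying by $q^{-\Lambda\cdot N-D(N,N)/2}X^{|N|}$ and summing, we get
$$\Phi_\Lambda=\Phi_0\,\sum_N\beta_N\,q^{-\Lambda\cdot N-D(N,N)/2}X^{|N|}.$$
Finally, let $N$ count the types of $c$. Since $\sum_\sfa D(\sfa,\sfa)N_\sfa=\sum_id_{ii}n_i$, we
have $\dim c-d_\alpha=\sum_kr_k-\Lambda\cdot N-D(N,N)/2$.
\end{proof}

\subsection{Adding loops}\label{ss:adding}
Now $\Gamma$ is arbitrary. Let $\Gamma^+$ be obtained by adding one loop at each vertex, and mark
the objects attached to it by $+$. Let $\bfk'$ be the localization of $\bfk[\omega]$ at all monic
polynomials in $\omega$. It is faithfully flat over $\bfk$. We make it a $\bfk^+$-algebra by giving
each new loop the weight $\omega$, which is a unit. Set
$$\Pi=\sum_\nu\prod_{k\neq l,\ \nu_k=\nu_l}(x_l-x_k+\omega)\,e(\nu)\in\bfk'\Sym.$$

\begin{lemma}\label{lem:factor}
There is a $\Sym$-linear algebra homomorphism
$\pi:\bfk'R^{\Lambda,+}(\alpha)\to\bfk'\RL(\alpha)$ which is the projection onto a direct factor.
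The element $\pi(\Pi)$ is invertible, and $t(\pi(b))=t^+(\Pi b)$ for all $b$.
\end{lemma}

\begin{proof}
In $\bfk'\calA$ we have $\tau_k^+e(\nu)=\tau_ke(\nu)$ if $\nu_k\neq\nu_{k+1}$, and
$$\tau_k^+e(\nu)=\big(\tau_k\,(x_{k+1}-x_k+\omega)-p_{\nu_k}\big)e(\nu)$$
otherwise. So $\bfk'R^+(\alpha)\subset\bfk'R(\alpha)$, with equality after inverting $\Pi$. The two
cyclotomic ideals have the same generator. This defines $\pi$, and shows that it becomes an
isomorphism after inverting $\Pi$. The formula for $t$ follows from $\mu^+=\mu/\Pi$.

The image of $\Pi$ is a monic polynomial in $\omega$ over $\Z(\RL(\alpha))^\JM$, which is a finite
$\bfk$-algebra. Hence it divides a monic polynomial in $\bfk[\omega]$, and $\pi(\Pi)$ is
invertible. By finiteness its inverse is $f(\pi(\Pi))$ for some polynomial $f$ over $\bfk'$. Thus
$\Pi^N(1-\Pi f(\Pi))=0$ in $\bfk'R^{\Lambda,+}(\alpha)$ for some $N\geqslant 1$. Then
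$e=(\Pi f(\Pi))^N$ is a central idempotent. The element $\Pi$ is invertible on the factor cut out
by $e$ and nilpotent on the other one. The lemma follows.
\end{proof}

\section{The center and the cohomology of quiver varieties}

\subsection{Quiver varieties}
Let $V$, $W$ be $I$-graded vector spaces of dimensions $\alpha$, $\Lambda$. A framed representation
consists of a representation of the double of $\Gamma$ on $V$ and of maps $W_i\to V_i$,
$V_i\to W_i$. Let $E_i$ be the direct sum of the sources of all maps with target $V_i$. The
incoming maps give $\pi_i:E_i\to V_i$. The outgoing maps, with the usual signs, give
$\sigma_i:V_i\to E_i$. The variety $\frakM=\frakM(\Lambda,\alpha)$ parametrizes the framed
representations such that $\pi_i\sigma_i=0$ for all $i$ and $V$ is generated by the image of $W$.
It is empty or smooth of dimension $2d_\alpha$. The projective subvariety
$\frakL=\frakL(\alpha)$ is the locus where the representation on $V$ is nilpotent and the maps
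$V_i\to W_i$ vanish.

Let $\tT$ be the torus whose character lattice has the basis $\hbar_h$, $y_{i,r}$, $\vep$, and
let $T=\Ker\vep$. It acts on $\frakM$ by rescaling the maps. The weights are fixed by asking that
the trivial bundle $\calW_i$ have the weights $y_{i,r}$, and that the complex of tautological
bundles
$$\calV_i(\vep)\xrightarrow{\ \sigma_i\ }
\calE_i=\calW_i\oplus\bigoplus_{h:j\to i}\calV_j(-\hbar_h)\oplus
\bigoplus_{h:i\to j}\calV_j(\hbar_h+\vep)\xrightarrow{\ \pi_i\ }\calV_i$$
be equivariant. Here $(\lambda)$ is the twist by the character $\lambda$. The map $\pi_i$ is onto,
so $\calK_i=\Ker\pi_i$ is a vector bundle. The \emph{Kirwan map}
$\kappa:\Sym[\vep]\to H^*_{\tT}(\frakM,\bbZ)$ evaluates a symmetric polynomial at the Chern roots
of the $\calV_i$. We keep the same letter for its specializations.

We use the following known facts. The series \eqref{eq:Phi} makes sense for any quiver.

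\begin{proposition}\label{prop:known}
(a) The group $H_*(\frakL,\bbZ)$ is free and spanned by algebraic cycles, and the restriction
$H^*(\frakM,\bbZ)\to H^*(\frakL,\bbZ)$ is invertible. Hence $H^*_{\tT}(\frakM,\bbZ)$ and
$H_*^{\tT}(\frakL,\bbZ)$ are mutually dual free $\bfk[\vep]$-modules of rank $\chi(\frakM)$. They
commute with change of torus and of coefficients.

(b) The Kirwan map is surjective.

(c) We have $\sum_\alpha X^\alpha q^{-d_\alpha}\sum_jq^j\operatorname{rk}
H^{2j}(\frakM(\Lambda,\alpha),\bbZ)=\Phi_\Lambda/\Phi_0$.
\end{proposition}

\begin{proof}
Part $(a)$ is \cite[thm.~7.3.5]{Na}. Loops are excluded there, but they do not affect the
argument, which we recall. Rescaling all maps gives a $\bbC^\times$-action with a projective fixed
locus $F$. All points have a limit at $0$, and $\frakL$ consists of those with a limit at $\infty$.
The diagonal of $F$ is the zero locus of a transversal section of a vector bundle whose class is a
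combination of external products. This bundle comes from the fixed part of the complex in
\cite[sec.~3.4]{MN}. By \cite{ES}, the Chow group of $F$ is free and equal to its homology. One
concludes with the Bia\l ynicki-Birula decomposition.

Part $(b)$ is \cite[thm.~1.2, cor.~1.5]{MN}. Part $(c)$ is Hausel's formula \cite[(9)]{Ha}. See also
\cite[thm.~1.1]{Wy}, with $\mathbb L=q^{-1}$. In these references $N_{(i,m)}$ is the multiplicity of
$m$ in the $i$-th partition.
\end{proof}

\subsection{Hecke correspondences}

\subsubsection{One step}\label{ss:step}
Let $X$ be a projective $\tT$-scheme with an equivariant map to $\frakM(\Lambda,\beta)$ whose image
lies in $\frakL(\beta)$. Fix $i\in I$, $m\geqslant 1$, and an equivariant subbundle
$\calN\subset\calV_i|_X$ killed by $\sigma_i$. On the Grassmann bundle of rank $m$ quotients $\calS$
of $\calK_i|_X$, the map $\sigma_i$ induces a map $(\calV_i/\calN)(\vep)\to\calS$. Let $X'$ be its
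zero scheme and $\rho:X'\to X$ the projection.

On $X'$ put $\calV'_i=\calE_i/\Ker(\calK_i\to\calS)$, and $\calV'_j=\calV_j$ for $j\neq i$. There
is an exact sequence
$$0\to\calS\to\calV'_i\to\calV_i\to 0.$$
Let all maps with source $\calV'_i$ factor through $\calV_i$, and lift the maps with target
$\calV_i$ by means of $\calE_i\to\calV'_i$. The relation at $i$ holds by the definition of $X'$, and
the other relations are unchanged. A subrepresentation containing the image of $W$ maps onto
$\calV$. So it contains the image of $\calE_i$, and it equals $\calV'$. We get an equivariant map
$X'\to\frakM(\Lambda,\beta+m\alpha_i)$ with image in the central fiber. Note that $\sigma'_i$ kills
$\calS$.

Let $\Theta$ be the map from the equivariant Chow group of $X$ to that of $X'$ given by flat
pull-back followed by the localized top Chern class \cite[sec.~14.1]{F}. For a bundle $\calE$ with
Chern roots $\xi_a$, write $c_u(\calE)=\prod_a(u-\xi_a)$. The Gysin formula for Grassmann bundles
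gives, for $f$ symmetric in $u_1,\dots,u_m$,
\begin{equation}\label{eq:gysin}
\rho_*(f(\calS)\cap\Theta\xi)=\pm\Res_u\Big(f(u)\prod_{a<b}(u_b-u_a)
\prod_{a=1}^mu_a^{m-a}\,\frac{c_{u_a}((\calV_i/\calN)(\vep))}{c_{u_a}(\calK_i)}\Big)\cap\xi.
\end{equation}
The sign is $+$ if $m=1$. Let the $x_k$ be the Chern roots of $\calV$, with $x_k$ belonging to the
vertex $\nu_k$. Then
$$\frac{c_u(\calV_i(\vep))}{c_u(\calK_i)}=\frac{\prod_k\zeta_{\nu_k,i}(u-x_k)}{a_i^\Lambda(u)},
\qquad
\zeta_{ji}(z)=\frac{(z(z-\vep))^{\delta_{ij}}}
{\prod_{h:j\to i}(z+\hbar_h)\prod_{h:i\to j}(z-\hbar_h-\vep)}.$$
At $\vep=0$ we have $\zeta_{\nu_k\nu_l}(x_l-x_k)=\pm(C_{kl}^{-1})_\nu$.

\subsubsection{The class of a word}
Let $c$ be a word and $\nu=\nu_c$. Starting from the point $\frakL(0)$, apply the construction $n$
times, with $m=1$ and $i=\nu_1,\dots,\nu_n$. Let $\calS_k$ be the line bundle created at step $k$.
At step $k+1$ take $\calN=\calS_k$ if $k$ is a link, and $\calN=0$ otherwise. Towers of this kind
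were used by Negu\c t for the Jordan quiver \cite{Ne}. Cap the resulting cycle with $z^b$, where
$x_k=c_1(\calS_k)$, and push it to $\frakL$. This defines $[c]\in H_*^{\tT}(\frakL,\bbZ)$. By
\eqref{eq:gysin}, for $g\in\Sym[\vep]$ we have
\begin{equation}\label{eq:pairing}
\int_{[c]}\kappa(g)=\Res\frac{g_\nu\,z^b\,\prod_{k<l}\zeta_{\nu_k\nu_l}(x_l-x_k)}
{\prod_ka^\Lambda_{\nu_k}(x_k)\prod_{k\ \mathrm{link}}(x_{k+1}-x_k-\vep)}.
\end{equation}
This functional lowers degrees by the integer $\dim c$ in \eqref{eq:dim}. Write
$\langle g,c\rangle$ for its value at $\vep=0$. The simple reflections in $\gamma_c$ are distinct,
so $(\gamma_c)_1=\prod_{k\ \mathrm{link}}B_{k,k+1}\,z^be(\nu)$. Therefore
\begin{equation}\label{eq:key}
t(g\,\gamma_c)=\pm\,p^c\,\langle g,c\rangle,\qquad\forall g\in\Sym,
\end{equation}
with a sign depending only on $c$.

\subsection{A lower bound for the center}

\subsubsection{Quivers without loops}
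The next lemma is contained in \cite[thm.~A(1)]{HMSW}, which builds on \cite[prop.~12.3.2]{Na}. We
include the argument in our conventions.

\begin{lemma}\label{lem:noloop}
Assume that $\Gamma$ has no loop. For any field $K$ we have
$\dim\Z(K\otimes_\bbZ\RL(\alpha)_0)^\JM\geqslant\chi(\frakM)$.
\end{lemma}

\begin{proof}
We use non-equivariant Chow groups $A_*$. Take $X=\frakL(\alpha-m\alpha_i)$ and $\calN=0$ in
Section \ref{ss:step}. We claim that, for $\alpha\neq 0$, the push-forwards of the classes
$f(\calS)\cap\Theta\xi$ span $A_*(\frakL)$ as $i,m,f,\xi$ vary.

Let $\frakL_i^{\geqslant m}\subset\frakL$ be the closed subset where
$\dim\Ker\sigma_i\geqslant m$, and $\frakL_i^m$ its open subset where equality holds. By nilpotency
$\frakL=\bigcup_i\frakL_i^{\geqslant 1}$. Since there is no loop at $i$, we have
$\Ker(\sigma'_i)/\calS=\Ker\sigma_i$ at each point of $X'$. So $X'$ maps to
$\frakL_i^{\geqslant m}$, and the preimage of $\frakL^m_i$ is $\rho^{-1}(U)$, where $U\subset X$ is
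the open set on which $\sigma_i$ is injective. Over $U$ the section defining $X'$ is regular, and
$\rho^{-1}(U)$ is the Grassmann bundle of quotients of $\calK_i/\calV_i$. It maps isomorphically to
$\frakL_i^m$, the inverse being the quotient by $\Ker\sigma'_i$. Thus the restrictions of our classes
span $A_*(\frakL_i^m)$. The claim follows from the exact sequences
$$A_*(\frakL_i^{\geqslant m+1})\to A_*(\frakL_i^{\geqslant m})\to A_*(\frakL_i^m)\to 0$$
by descending induction on $m$.

Now iterate the claim and use \eqref{eq:gysin}. We find that $A_*(\frakL)$ is spanned by classes
$\eta$ such that
$$\int_\eta\kappa(g)=\pm\Res(g_\nu F\mu_\nu/\Delta')=\pm\,t(g\,\tau_wFe(\nu)).$$
Here $\nu=(i_1^{m_1},\dots,i_\ell^{m_\ell})$, $F$ is a polynomial, $\Delta'$ is the product of the
Vandermonde determinants of the blocks, and $w$ is the longest element of $\prod_k\frakS_{m_k}$.
The second equality holds because $\tau_we(\nu)$ is the Demazure operator of $w$, in which the
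coefficient of $1$ is $\pm1/\Delta'$.

So, if $g\in K\otimes_\bbZ\Sym_0$ vanishes in $K\otimes_\bbZ\RL(\alpha)_0$, then $\kappa(g)=0$ in
$H^*(\frakM,K)$ by Proposition \ref{prop:known}$(a)$. By part $(b)$ of that proposition, the
Jucys-Murphy center surjects onto $H^*(\frakM,K)$.
\end{proof}

\subsubsection{Localization}
Let $K$ be an algebraically closed field, and $\phi:\bfk\to K$ a homomorphism with $\phi(p)\neq 0$.
Let $\widetilde\Gamma$ be the quiver with vertex set $I\times K$ and with an arrow
$(i,\lambda)\to(j,\lambda-\phi(\hbar_h))$ for each $h:i\to j$ and $\lambda\in K$. It has no loop.
Set $\widetilde\Lambda_{(i,\lambda)}=\#\{r\,;\,\phi(y_{i,r})=\lambda\}$. Below, $\widetilde\alpha$
runs over the dimension vectors of $\widetilde\Gamma$ which project to $\alpha$. Each of them is
supported on a finite subquiver. The first part of the next lemma adapts the isomorphism of
Brundan-Kleshchev \cite{BK} and Rouquier \cite{Ro}.

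\begin{lemma}\label{lem:loc}
(a) There is an isomorphism
$K\RL(\alpha)\simeq\prod_{\widetilde\alpha}K\otimes_\bbZ R^{\widetilde\Lambda}(\widetilde\alpha)_0$
which identifies the Jucys-Murphy center with the product of the Jucys-Murphy centers.

(b) We have $\chi(\frakM)=\sum_{\widetilde\alpha}\chi(\frakM(\widetilde\Lambda,\widetilde\alpha))$.
\end{lemma}

\begin{proof}
The $\widetilde\alpha$ label the maximal ideals of $K\Sym$. The algebra $K\RL(\alpha)$ and its
Jucys-Murphy center are finite dimensional, so they are the products of their completions at these
ideals. The completion of $K\Pol$ at $\widetilde\alpha$ is
$$\widehat\Pol=\bigoplus_{\widetilde\nu}K[[\widetilde x_1,\dots,\widetilde x_n]]\,e(\widetilde\nu),
\qquad\widetilde\nu_k=(\nu_k,\lambda_k),\quad\widetilde x_k=x_k-\lambda_k,$$
where $\widetilde\nu$ has weight $\widetilde\alpha$. This is also the completion at the origin of
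the ring $\Pol$ attached to $(\widetilde\Gamma,\widetilde\alpha)$ with zero parameters. The actions
of $\frakS_n$ agree, hence so do the completed rings of symmetric polynomials.

By Lemma \ref{lem:PBW}, both completed quiver-Hecke algebras embed in the skew group algebra of
$\frakS_n$ over the total ring of fractions of $\widehat\Pol$. We claim that
$$\tau_ke(\widetilde\nu)\in\widetilde\tau_k\,e(\widetilde\nu)\,\widehat\Pol{}^\times+\widehat\Pol.$$
If $\widetilde\nu_k\neq\widetilde\nu_{k+1}$, this holds because $A_{k,k+1}$ and $\widetilde A_{k,k+1}$
differ by a unit and $B_{k,k+1}e(\widetilde\nu)\in\widehat\Pol$. If
$\widetilde\nu_k=\widetilde\nu_{k+1}=(i,\lambda)$, then $P=P_{ii}(x_k,x_{k+1})$ is a unit on this
component because $\phi(p_i)\neq 0$, and
$$\tau_ke(\widetilde\nu)=\big(\widetilde\tau_kP+(p_i-P)/(x_{k+1}-x_k)\big)e(\widetilde\nu).$$
So the two completed algebras coincide. The generators of the cyclotomic ideals differ by a unit.
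This proves $(a)$.

Let $T_\phi\subset T$ be the common kernel of the characters killed by $\phi$. Its character group
is a subgroup of $(K,+)$. At a point fixed by $T_\phi$ the space $V$ is a $T_\phi$-module. Its weight
decomposition gives
$\frakM^{T_\phi}=\bigsqcup_{\widetilde\alpha}\frakM(\widetilde\Lambda,\widetilde\alpha)$, as in
\cite[sec.~4.1]{Na}. The varieties $\frakM$ and $\frakM^{T_\phi}$ have the same $T$-fixed points,
hence the same Euler characteristic.
\end{proof}

Lemmas \ref{lem:noloop} and \ref{lem:loc} give the following, for any quiver.

\begin{corollary}\label{cor:lower}
If $K$ is an algebraically closed field over $\bfk$ in which $p\neq 0$, then
$\dim\Z(K\RL(\alpha))^\JM\geqslant\chi(\frakM)$. \qed
\end{corollary}

\subsection{Proof of the main results}
We abbreviate $\RL=\RL(\alpha)$, $\Z=\Z(\RL)$, $\Z^\JM=\Z(\RL)^\JM$, $H=H_T^*(\frakM,\bbZ)$ and
$\chi=\chi(\frakM)$.

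\begin{proposition}\label{prop:free}
The $\bfk$-modules $\RL$ and $\Tr(\RL)$ are free, the form $t$ is symmetrizing, and
$\Z[p^{-1}]=\Z^\JM[p^{-1}]$. If $\Gamma$ has enough loops, then the standard words give a basis of
$\Tr(\RL)$.
\end{proposition}

\begin{proof}
Assume first that $\Gamma$ has enough loops. By Lemma \ref{lem:count} and Proposition
\ref{prop:known}$(c)$,
\begin{equation}\label{eq:betti}
\sum_{c\in\Std(\alpha)}q^{\dim c}=\sum_jq^j\operatorname{rk}H^{2j}(\frakM,\bbZ).
\end{equation}
Let $K$ be as in Corollary \ref{cor:lower}. Propositions \ref{prop:form} and \ref{prop:span} give
$$\chi\leqslant\dim\Z(K\RL)^\JM\leqslant\dim\Z(K\RL)=\dim\Tr(K\RL)\leqslant\#\Std(\alpha)=\chi.$$
So equality holds throughout. Taking for $K$ an algebraic closure of the fraction field of $\bfk$,
we see that the spanning set of Proposition \ref{prop:span} is linearly independent. Thus
$\Tr(\RL)$ is free, and $\Z$ commutes with base change by Section \ref{ss:sym}. The equalities now
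show that $K(\Z/\Z^\JM)=0$ for all $K$ as above. Since $\Z/\Z^\JM$ is finitely generated, it
vanishes after inverting $p$.

For a general quiver, apply this to $\Gamma^+$ and use Lemma \ref{lem:factor}. The algebra
$\bfk'\RL$ is a direct factor of $\bfk'R^{\Lambda,+}$. So it is projective over $\bfk'$, and so is
its cocenter. After inverting $p$, its center is the image of the symmetric polynomials. The form
$t$ is symmetrizing on it, since it differs from the restriction of $t^+$ by a central unit. These
properties descend to $\bfk$ by faithful flatness. Finally, graded finite projective
$\bfk$-modules are free.
\end{proof}

\subsubsection{Proof of Theorems 1 and 2}
Let $g\in\Sym$ with $\kappa(g)=0$ in $H$. By \eqref{eq:pairing} and \eqref{eq:key} we have
$t(g\gamma_c)=0$ for each word $c$. The words span the cocenter and $t$ is symmetrizing, so $g$
vanishes in $\RL$. Since $\kappa$ is onto, we obtain a surjective graded homomorphism
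$H\to\Z^\JM$. The source is free of rank $\chi$. The target has rank at least $\chi$, by Corollary
\ref{cor:lower} at the generic point. So the map is invertible. This proves Theorem 2$(a)$.
Theorems 1 and 2$(b)$ now follow from Proposition \ref{prop:free} and Section \ref{ss:sym}.

For Theorem 2$(c)$, set $H_G=H_G^*(\frakM,\Bbbk)$. If $\Omega$ is empty, we let the factor of $G$
with weight $\hbar$ act trivially. The module $H_G$ is graded and free over $\Bbbk[\hbar,y_{i,r}]$,
and $H_G/(\hbar-1)=\Z(\RL(\alpha)_1)$ by part $(b)$. Let $F_d$ be the image in this ring of the
symmetric polynomials of total degree at most $d$ in the $x$'s and $y$'s. The degree $d$ part of
$H_G$ maps onto $F_d$ by Kirwan surjectivity. It maps injectively because $\hbar$ is not a zero
divisor. Hence $H_G\simeq\bigoplus_dF_d\,\hbar^d$, which is the Rees algebra. \qed

\subsubsection{Proof of Theorem 3}
By Proposition \ref{prop:known}$(a)$ and the Nakayama lemma, we may set $\vep=0$ in the assertions
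on spanning sets and bases. We identify $H_*^T(\frakL,\bbZ)$ with $\Hom_\bfk(H,\bfk)$.

Assume that $\Gamma$ has enough loops, and consider the map
$$H\to\bfk^{\Std(\alpha)},\qquad\kappa(g)\mapsto(\langle g,c\rangle)_c.$$
It preserves degrees if the basis vector $c$ is placed in degree $\dim c$. By \eqref{eq:betti} the
two free modules have the same graded rank. So the determinant has degree zero, i.e., it is an
integer. Let $K$ be any field, and specialize $\hbar_h\mapsto 1$, $y_{i,r}\mapsto 0$. By
\eqref{eq:key} the map becomes, up to signs, the composition
$$KH\to\Z(K\RL)\to\Hom_K(\Tr(K\RL),K),$$
which is invertible by Theorems 1 and 2. So the determinant is $\pm1$, and the classes of the
standard words form a basis.

Now let $\Gamma$ be arbitrary, and use the notation of Section \ref{ss:adding}. By Theorem 2$(a)$,
the map $\pi$ induces a $\Sym$-linear homomorphism $\bfk'H^+\to\bfk'H$. The element $\Pi$ is
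invertible in $\bfk'H$. Formula \eqref{eq:pairing} gives
$\langle\Pi g,c\rangle^+=\pm\langle g,c\rangle$. Let $\theta$ be a linear form on $\bfk'H$. Then
$g\mapsto\theta(\Pi^{-1}g)$ is a linear form on $\bfk'H^+$, so it equals
$\sum_c\lambda_c\langle g,c\rangle^+$ for some $\lambda_c\in\bfk'$. Replacing $g$ by $\Pi g$, we get
$\theta=\sum_c\pm\lambda_c\langle\,\cdot\,,c\rangle$. So the classes $[c]$ span over $\bfk'$, hence
over $\bfk$ by faithful flatness. With Proposition \ref{prop:known}$(a)$, $(b)$, this proves
part $(a)$.

The inclusion $H\simeq\Z^\JM\subset\Z$ is invertible after inverting $p$. Its transpose is therefore
an injection $\Tr(\RL)\to H^T_*(\frakL,\bbZ)$. By \eqref{eq:key} it takes $\Tr(\gamma_c)$ to
$\pm p^c[c]$. Since $\Z$ is dual to $\Tr(\RL)$, part $(b)$ follows.

If $\Gamma$ has enough loops, this injection is diagonal in the bases of standard words, with
entries $\pm p^c$. This gives the formula for $\Z/\Z^\JM$. It follows that
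$\Z(K\RL)=\Z(K\RL)^\JM$ if and only if $p^c$ is invertible in $K$ for all standard $c$. If
$n_i\leqslant 1$, then $p_i$ occurs in no $p^c$. If $\frakM\neq\emptyset$, each connected component
of the support of $\alpha$ contains a vertex with $\Lambda_i>0$. So the algorithm of Lemma
\ref{lem:count} exhausts the set of letters $\{((i,n_i),0)\,;\,n_i>0\}$. It yields a standard word
with $p^c=\prod_{n_i>0}p_i^{n_i-1}$. Part $(c)$ is proved. \qed

\begin{example}
Take one vertex with $g\geqslant 1$ loops, $\Lambda=1$ and $n=2$. Set $y_{1,1}=0$, so that $x_1=0$.
The algebra $\RL$ is commutative, with basis $1,x_2,\dots,x_2^{2g-2},\tau_1$. We have
$\tau_1x_2=p$ and $p\,\tau_1=x_2\,Q_{ii}(0,x_2)$. The Jucys-Murphy center has the basis
$1,x_2,\dots,x_2^{2g-2},p\,\tau_1$. It is generated by $x_2$ with the relation
$\prod_h(x_2^2-\hbar_h^2)=0$, and this is the equivariant cohomology of
$\frakL=\mathbb P^{2g-1}$.
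\end{example}

\appendix

\section{The symmetrizing form}\label{app:form}

We prove Proposition \ref{prop:form}. The degree of $\mu_\nu$ is independent of $\nu$, so $t$ is
homogeneous.

\subsection{The trace property}

\begin{lemma}\label{lem:coef}
For $b\in R(\alpha)$ we have $b_{s_k}=A_{k,k+1}F$, where the denominator of each $F_\nu$ is a product
of differences $x_l-x_j$ with $\{j,l\}\neq\{k,k+1\}$.
\end{lemma}

\begin{proof}
The element $b$ is a combination of the $\varphi_w$ with coefficients in $\Pol[\Delta^{-1}]$. So
$b_{s_k}\in A_{k,k+1}\Pol[\Delta^{-1}]$. Next, each $\tau_k$ preserves the subspace $\Pol$ of the
$\calA$-module $\Pol[\Delta^{-1}]$. So $b$ is a $\Sym$-linear endomorphism of $\Pol$. The Demazure
operator $\partial=\sum_ww\Delta^{-1}$ is a Frobenius form for $\Pol$ over $\Sym$. Hence
$b\in\Pol\partial\Pol$, and $\Delta b_{s_k}\in\Pol$. The factors $x_{k+1}-x_k+\hbar_h$ of the
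numerator of $A_{k,k+1}$ are prime to $\Delta$, so their product divides $\Delta b_{s_k}$.
\end{proof}

It is clear that $t(fb)=t(bf)$ for $f\in\Pol$. Write $s=s_k$, $A=A_{k,k+1}$ and $B=B_{k,k+1}$. Then
$$(\tau_kb)_1=s(A)\,b_s+Bb_1,\qquad(b\tau_k)_1=A\,s(b_s)+Bb_1.$$
Since $\mu$ is invariant, we get
$$t(\tau_kb-b\tau_k)=\sum_\nu\Res\,(Y-s(Y))_\nu,\qquad Y=s(A)\,b_s\,\mu.$$
By Lemma \ref{lem:coef} we have $Y=C_{k,k+1}\,\mu\,F$. No factor of its denominator involves both
$x_k$ and $x_{k+1}$. So the sum vanishes by (R1), and $t$ is a trace on $R(\alpha)$. By (R2) we have
$t(a^\Lambda(x_1)b)=0$ for all $b$. Hence $t$ kills the cyclotomic ideal.

\subsection{Non-degeneracy}\label{ss:nondeg}
Assume that $\Gamma$ has enough loops. In the zero fiber all $p_i$ vanish. So $\tau_w=\varphi_w$
does not depend on the reduced word, we have $\tau_wf=w(f)\tau_w$ for $f\in\Pol_0$, and
$$Q_{ij}(u,v)=\pm(u-v)^{d_{ij}},\qquad(C_{kl})_\nu=Q_{\nu_k\nu_l}(x_k,x_l).$$
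Given $w$ and $\nu$, put
$$F_k=x_k^{\Lambda_{\nu_k}}\prod_{l<k,\ w(l)<w(k)}Q_{\nu_l\nu_k}(x_l,x_k).$$
Let $u=s_1\cdots s_{k-1}$. Its inversions are the pairs $(l,k)$ with $l<k$. Therefore
$$\tau_wF_k\,e(\nu)=\tau_{wu^{-1}}\,a^\Lambda(x_1)\,\tau_u\,e(\nu),$$
which is zero in $\RL(\alpha)_0$. So $\RL(\alpha)_0$ is spanned by the elements $\tau_wx^ae(\nu)$ with
$0\leqslant a_k<\deg F_k$. For polynomials $f,f'$, formula \eqref{eq:t} gives
$$t\big(e(\nu')f'\tau_{w'^{-1}}\,\tau_wfe(\nu)\big)=
\delta_{w,w'}\,\delta_{\nu,\nu'}\Res\big(ff'/F_1\cdots F_n\big).$$
By (R3), our spanning family has a homogeneous dual family in $\RL(\alpha)_0$.

Lift both families to homogeneous elements of $\RL(\alpha)$. By the Nakayama lemma, the first one
spans, and the matrix of $t$ between the two is invertible. So the first family is a basis and $t$ is
symmetrizing. \qed

\section{Relations}\label{app:relations}

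We prove Proposition \ref{prop:swap}, using the description of the zero fiber in Section
\ref{ss:nondeg}. Concatenation gives maps
$\Tr(R(\beta)_0)\otimes\Tr(R(\beta')_0)\to\Tr(R(\beta+\beta')_0)$. So it is enough to treat two
blocks, of types $(i,m)$ and $(j,m')$, in $\Tr(R(m\alpha_i+m'\alpha_j)_0)$. The statement is
symmetric, so we assume that $m\geqslant m'$. Let $z,z'$ be the variables of the blocks, and
$Q=Q_{ij}(z,z')$. We must exchange the blocks in the presence of a polynomial $Q^{m'}f$.

If $m=m'=1$, this is the identity $\Tr(\tau_1^2fe(i,j))=\Tr(\tau_1fe(i,j)\tau_1)$. From now on
$m\geqslant 2$.

\subsection{Shuffles}
Take ordered sets $U=\{u_1<\dots<u_m\}$ and $U'$, of sizes $m,m'$ and colors $i,j$. Let $\pi$ be the
permutation of $U\sqcup U'$ which takes each element to its cyclic successor in its own set. A
\emph{shuffle} is a bijection $o:U\sqcup U'\to[1,m+m']$ which is increasing on $U$ and on $U'$. It
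determines a sequence of colors $\nu_o$ and a permutation $w_o=o\pi o^{-1}$. Put
$$[o,f]=\Tr\big(\tau_{w_o}\,f(x_{o(u)},x_{o(u')})\,e(\nu_o)\big),\qquad u\in U,\ u'\in U'.$$
Inside this trace any factor $x_k$ may be replaced by $x_{w_o(k)}$. In particular the choice of
$u,u'$ is irrelevant.

Let $2\cro(o)$ be the number of pairs $(u,u')\in U\times U'$ whose order under $o$ differs from that
of $(\pi u,\pi u')$. The length of $w_o$ is $m+m'-2+2\cro(o)$, so $\cro(o)$ is an integer by parity.

\begin{lemma}\label{lem:move}
Let $o$ and $o'=s_ko$ be shuffles. Then $|\cro(o')-\cro(o)|\leqslant 1$, and

(a) if $\cro(o')=\cro(o)+1$, then $[o',f]=[o,Qf]$,

(b) if $\cro(o')=\cro(o)$, then $[o',f]=[o,f]$.
\end{lemma}

\begin{proof}
We have $w_{o'}=s_kw_os_k$, which gives the inequality. One of the places $k,k+1$ belongs to $U$ and
the other one to $U'$.

In case $(a)$ we have $\tau_{w_{o'}}=\tau_k\tau_{w_o}\tau_k$. Move the first factor to the end and use
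the relation for $\tau_k^2$.

In case $(b)$, the permutation $w_o$ does not preserve $\{k,k+1\}$, because $m\geqslant 2$. So $w_o$
and $s_kw_os_k$ are distinct and have the same length. Hence exactly one of $s_kw_o$, $w_os_k$ is
shorter than $w_o$. Up to exchanging $o$ and $o'$, we have $\tau_{w_o}=\tau_k\tau_w$ and
$\tau_{w_{o'}}=\tau_w\tau_k$ for some $w$. The claim follows from the cyclicity of the trace.
\end{proof}

\subsection{Proof of Proposition \ref{prop:swap}}
By Lemma \ref{lem:move}, the class $[o,Q^{m'-\cro(o)}f]$ is constant along any chain of adjacent
shuffles with $\cro(o)\leqslant m'$. Start with $U$ placed before $U'$. Move $u_m$ through $U'$ one
step at a time, then $u_{m-1}$, and so on. Each shuffle which occurs has the form
$$u_1<\dots<u_{k-1}<U'_-<u_k<U'_+<u_{k+1}<\dots<u_m,\qquad U'=U'_-\sqcup U'_+.$$
We count the pairs which contribute to $2\cro(o)$.
\begin{itemize}
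\item If $k=m$, each of $u_{m-1}$ and $u_m$ lies in $|U'_-|$ pairs.
\item If $1<k<m$, then $u_{k-1}$, $u_k$ and $u_m$ lie in $|U'_-|$, $|U'_+|$ and $m'$ pairs
respectively.
\item If $k=1$, each of $u_1$ and $u_m$ lies in $|U'_+|$ pairs.
\end{itemize}
No other element of $U$ contributes. So $\cro(o)\leqslant m'$ along the chain, and $\cro(o)=0$ at both
ends. The chain ends with $U'$ placed before $U$. The equality of the classes at the two ends is the
required relation. \qed

\end{document}
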